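\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\interior}{int}

\title{Modular links in the Lorenz equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that after a change of time, the Lorenz equations with $\sigma\geq1$ and $\beta<2\sigma$ are monotone with respect to a light cone on each side of the plane $x=0$. We use this to prove that a single orbit forces the closed geodesics of the modular surface to appear in the Lorenz flow. If the origin is of Lorenz type, and its separatrix changes sides and then turns $n$ times, every modular link with partial quotients at most $n-2$ is realized by periodic orbits. The proof assumes no hyperbolicity and no proximity to special parameters, and does not use a computer.
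\end{abstract}
\maketitle

\section{Introduction}

This paper is motivated by the theorem of Ghys \cite{Ghys} that the closed orbits of the geodesic flow on the modular surface, viewed in the complement of a trefoil in $S^3$, form exactly the links carried by the Lorenz template of Birman and Williams \cite{BW}. The template comes from a geometric model. One would like to know how much of this coincidence belongs to the equations themselves,
\begin{equation}\label{eq:Lorenz}
\dot x=\sigma(y-x),\qquad \dot y=\rho x-y-xz,\qquad \dot z=xy-\beta z .
\end{equation}

Bonatti and Pinsky \cite{BP} built an extended geometric model with an invariant trefoil, and showed that away from this trefoil it is equivalent to the compactified modular flow. Pinsky \cite{P17} had conjectured a similar relation for \eqref{eq:Lorenz} at the primary T-point, where the separatrices of the origin fall into the wing centres. She also suggested that at other parameters, including the classical ones, one should find a \emph{truncated} modular flow, losing more orbits as the separatrices miss the wing centres by more. We prove that the periodic orbits predicted by this picture exist, with an explicit level of truncation.

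Closed orbits of the modular flow correspond to primitive hyperbolic conjugacy classes in $\PSL_2(\mathbb Z)$, and thus to primitive cyclic words
\[
R^{j_1}L^{j_2}\cdots R^{j_{2k-1}}L^{j_{2k}},\qquad j_i\geq1,\qquad
R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad L=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
The $j_i$ are the partial quotients of a periodic continued fraction, and measure the excursions of the geodesic into the cusp. A \emph{modular link} is a finite union of closed orbits, and its \emph{height} is the largest exponent in its words.

We work in the parameter region
\[
\mathcal P=\{\sigma\geq1,\quad 0<\beta<2\sigma,\quad \sigma\rho>(\beta+1)(\beta+\sigma)\}.
\]
The last inequality says that the origin is a singularity of Lorenz type. For $\sigma=10$ and $\beta=\frac83$ it holds for all $\rho\geq4.65$. The wing centres lie in the planes $x=\pm\kappa$, where $\kappa=\sqrt{\beta(\rho-1)}$.

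\begin{definition}
Follow the unstable separatrix which leaves the origin into $x>0$. The parameter is \emph{switching} if $x$ has a zero along it. Its \emph{turning number} $n$ is then the number of times $x$ decreases through $-\kappa$ after the first zero and before the second, if there is one. We set $n=\infty$ if $x$ has only one zero and the separatrix does not return to the origin.
\end{definition}

We prove:

\begin{theorem}\label{thm:main}
At any switching parameter in $\mathcal P$ with turning number $n$, every modular link of height at most $n-2$ is isotopic to a union of periodic orbits of the Lorenz equations. The orbit corresponding to $R^{j_1}\cdots L^{j_{2k}}$ crosses the plane $x=0$ exactly $2k$ times.
\end{theorem}

The orientation of $S^3$ is chosen once, for all links together. The bound is close to the best one can expect, since a geometric Lorenz attractor whose separatrix turns $n$ times has no orbit of height above $n$.

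\begin{corollary}\label{cor:all}
If the parameter is in $\mathcal P$, and the separatrix crosses $x=0$ exactly once and is not homoclinic, then the Lorenz flow contains every modular link.
\end{corollary}

For finite $N$, the inequality $n\geq N$ can be checked on one finite piece of one orbit. At the classical parameters $\sigma=10$, $\rho=28$, $\beta=\frac83$, numerical integration gives about $25$ turns (cf.\ \cite{Lorenz,Viswanath}). With the same $\sigma$ and $\beta$, the hypothesis of Corollary~\ref{cor:all} is observed for $13.93<\rho<24.05$ \cite{Sparrow}. These numerical facts are neither proved nor used here.

The closest earlier result is due to Pinsky \cite{P23}. She showed that there are parameters at which the separatrices form a heteroclinic trefoil, and that at such parameters all Lorenz knot types occur. Igra \cite{Igra} and Cholewa and Igra \cite{CI} studied what persists at parameters sufficiently close to these. At specific parameters there are computer assisted proofs of the existence of the attractor \cite{Tucker}, of its short periodic orbits \cite{GT}, and of symbolic dynamics (see \cite{MSW} and its references). Theorem~\ref{thm:main} requires no heteroclinic connection, at the parameter or near it, and it produces an explicit family of links, which is infinite as soon as $n\geq4$.

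The main new tool is a quadratic cone. In the half space $x>0$ we use $\int x\,dt$ as time, and find that the equations become a competitive system in the sense of Hirsch \cite{Hirsch}; see \cite{Sanchez} for the general use of quadratic cones. A first consequence is that the recurrence inside one wing is planar.

\begin{theorem}\label{thm:planar}
Let $\sigma\geq1$ and $0<\beta<2\sigma$, and let $K$ be a compact invariant set of \eqref{eq:Lorenz} contained in $\{x>0\}$. Then $K$ projects injectively to the $(x,y)$ plane, and the flow on $K$ is topologically equivalent to the restriction of a Lipschitz flow of the plane. In particular every recurrent orbit in $K$ is stationary or periodic, and the periodic orbits in $K$ are unknotted and unlinked.
\end{theorem}

In Section~\ref{sec:cone} we find the cone and prove Theorem~\ref{thm:planar}. In Section~\ref{sec:turns} we use it to move the separatrix onto the strong stable manifold of the wing centre without losing turns. In Section~\ref{sec:butterfly} we join any switching parameter to one at which the fake horseshoe of \cite{BP} is present. In Section~\ref{sec:links} we carry its periodic orbits back by the fixed point index. Continuing periodic orbits in this way is an idea of Asimov and Franks \cite{AF}, and related arguments were applied to the Lorenz equations in \cite{P23,CI}.

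We do not exclude additional periodic orbits, so the question of orbit equivalence at the T-point raised in \cite{BP} is not settled here.

\section{The Lorenz equations in a half space}\label{sec:cone}

Put $\lambda=\sigma+1$, $r=\sigma(\rho-1)$ and $\alpha=\sigma-\beta/2>0$. In the coordinates $x$, $w=x+\sigma y$ and $u=\sigma z-x^2/2$, the equations are
\begin{equation}\label{eq:xwu}
\dot x=w-\lambda x,\qquad \dot w=x\,(r-u-x^2/2),\qquad \dot u=\alpha x^2-\beta u .
\end{equation}
In particular
\begin{equation}\label{eq:second}
\ddot x+\lambda\dot x+(u+x^2/2-r)\,x=0 .
\end{equation}
They commute with the half turn $(x,w,u)\mapsto(-x,-w,u)$. We call the $u$ direction \emph{vertical}; it is also the $z$ direction. The $u$ axis is invariant, and all other orbits meet $x=0$ transversally. The region $u\geq0$ is forward invariant, and along any orbit that is bounded in the past,
\begin{equation}\label{eq:filter}
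u(t)=\alpha\int_{-\infty}^te^{-\beta(t-s)}x(s)^2\,ds .
\end{equation}
We recall that $x^2+y^2+(z-\sigma-\rho)^2$ strictly decreases along orbits outside one of its sublevel sets, a ball $B$ containing the origin \cite{Sparrow}.

Let $H=\{x>0,\ u>0\}$. On $H$ we use the time $\theta$ given by $d\theta=x\,dt$, which is the pendulum angle familiar from the limit of large $\rho$ \cite{Sparrow}. With $P=x^2/2$, we obtain the vector field $G$ given by
\[
P'=w-\lambda x,\qquad w'=r-u-P,\qquad u'=\alpha x-\beta u/x .
\]
For a vector $(f,F,g)$ in the coordinates $(P,w,u)$, set
\[
Q(f,F,g)=g^2-(f+g)^2-F^2,\qquad C=\{Q\geq0,\ g\geq0\}.
\]
Nonzero vectors of the convex cone $C$ have $g>0$ and $f\leq0$, with $f=0$ only for vertical vectors. We say that $q_2$ is \emph{above} $q_1$, and $q_1$ is \emph{below} $q_2$, if $q_2-q_1\in C\setminus\{0\}$. Two points are \emph{related} if one is above the other.

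\begin{lemma}\label{lem:cone}
Let $q_1,q_2$ be solutions of $G$ in $H$ for $\theta_0<\theta<\theta_1$, each ending at time $\theta_1$ in $H$ or at a transverse intersection with $x=0$. If $q_2(\theta_1)$ is above $q_1(\theta_1)$, then $q_2(\theta)-q_1(\theta)\in\interior C$ for $\theta_0<\theta<\theta_1$. Likewise, the linearized flow of $G$ maps $C\setminus\{0\}$ into $\interior C$ in negative time.
\end{lemma}

\begin{proof}
Let $(f,F,g)$ be the difference of the solutions. At a given time, number them so that $x_1\leq x_2$, and put
\[
\ell=\frac2{x_1+x_2},\qquad k=\frac1{x_1}\geq\ell,\qquad \nu=\alpha\ell+\frac{\beta\ell u_2}{x_1x_2}>\alpha\ell .
\]
The difference of the $x$ coordinates is $\ell f$, so
\[
f'=F-\lambda\ell f,\qquad F'=-f-g,\qquad g'=\nu f-\beta kg .
\]
Differentiating $Q=-f^2-2fg-F^2$ gives
\begin{equation}\label{eq:Q}
Q'+(\lambda\ell+\beta k)\,Q=-(\lambda\ell+\beta k)\,F^2-(2\nu+\beta k-\lambda\ell)\,f^2 .
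\end{equation}
Now $2\nu+\beta k-\lambda\ell>(2\alpha+\beta-\lambda)\ell=(\sigma-1)\ell\geq0$. If $f$ and $F$ vanish on an interval then so does $g$. Hence $Q\exp\int(\lambda\ell+\beta k)\,d\theta$ is strictly decreasing. The integral converges at $\theta_1$, because $d\theta/x_i$ is the original time along $q_i$. Thus $Q>0$ before $\theta_1$, and $g$ cannot change sign. The linearized equation is the case $x_1=x_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
By \eqref{eq:filter}, $K\subset H$. If two points of $K$ were related, then by \eqref{eq:Q} the value of $Q$ on their difference would grow exponentially in negative time, which is impossible. So $|g|^2<|f+g|^2+|F|^2$ for the difference of any two points of $K$. In particular $K$ meets each vertical line at most once, and its periodic orbits project to disjoint simple closed curves. Moreover, the projection to the $(P+u,w)$ plane is bi-Lipschitz on $K$. It sends $G|_K$ to a Lipschitz vector field, which extends to the plane, and the Poincar\'e--Bendixson theorem applies.
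\end{proof}

\subsection{The separatrix and the wing centre}

From now on the parameter is in $\mathcal P$. The eigenvalues at the origin are $\mu$, $-\beta$ and $-\mu'$, where $\mu'=\mu+\lambda$ and $\mu\mu'=r$. The inequalities defining $\mathcal P$ give
\[
\beta<\mu<\mu',\qquad \varepsilon:=\beta/\kappa<1 .
\]
Let $p$ be the equilibrium in $H$. It has $x=\kappa$, and we write $w_p,u_p$ for its other coordinates. The flow is tangent to the plane $x=\kappa$ exactly along the vertical line through $p$. Let
\[
\Pi=\{x=0,\ w>0,\ u>0\},\qquad \Sigma=\{x=\kappa,\ \dot x>0,\ u>0\},
\]
and let $V$ be the open vertical ray going up from $p$. Along orbits, $x$ has a strict local maximum at points of $V$, and a strict local minimum at points of the opposite ray.

An \emph{arc} is an orbit starting at a point of $\overline\Pi$ with $w>0$, followed until it \emph{exits} through $x=0$, or forever if it does not exit. We also regard the corresponding initial piece $\Gamma$ of the separatrix as an arc, starting at the origin. Note that $\Gamma$ leaves the origin in finite $\theta$ time.

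\begin{lemma}\label{lem:order}
\leavevmode
\begin{enumerate}
\item No point of an arc is below $p$.
\item Once a nonstationary orbit has met the plane $x=\kappa$, it is unrelated to $p$ for as long as it stays in $H$. Its later meetings with this plane are transverse.
\item Initial points aside, no point of an arc starting on $\{u=0\}$ is above a point of any arc. This applies in particular to $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cone}, a point below $p$ has $x>\kappa$ in its past, and a point above $p$ has $x<\kappa$ in its past. This proves (1) and (2). For (3), follow both points backwards. The upper one has smaller $x$, so it reaches its initial point no later than the lower one. There it has $u=0$, so their difference, which lies in $C$, vanishes. The two points therefore coincide.
\end{proof}

\begin{lemma}\label{lem:osc}
A backward half orbit in $H$, on which $x$ is bounded and $x-\kappa$ does not change sign, is either $p$ or a part of $\Gamma$.
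\end{lemma}

\begin{proof}
If $\beta u>\alpha\sup x^2$ at some time, then $u\to\infty$ in the past, and $x$ has zeros by \eqref{eq:second} and Sturm comparison. So $u$ and $\dot w$ are bounded. As $w=\dot x+\lambda x$ has bounded averages over unit intervals, it is bounded too.

By \eqref{eq:filter}, $u-u_p$ has the sign of $x-\kappa$, so that
$\dot w=x\,(u_p-u+(\kappa^2-x^2)/2)$ has the opposite sign. Hence $w$ is monotone, and each backward limit point has either $x=0$ or $(x,u)=(\kappa,u_p)$. The backward limit set is compact, connected and invariant, so it is the origin or $p$. In the first case we are on $\Gamma$. In the second, $w-w_p$ has the sign opposite to that of $x-\kappa$, whereas
\[
x(t)-\kappa=\int_{-\infty}^te^{-\lambda(t-s)}(w(s)-w_p)\,ds .
\]
So $x\equiv\kappa$, and the orbit is $p$.
\end{proof}

\begin{lemma}\label{lem:limits}
Consider a uniformly bounded sequence of orbit segments in $\overline H$, for parameters converging in $\mathcal P$, with a bounded number of sign changes of $x-\kappa$.
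\begin{enumerate}
\item If their initial points tend to $p$, the whole segments tend to $p$.
\item If they are exiting arcs whose durations in the time $t$ tend to infinity, their exit points accumulate only at the origin and at the exit point of $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, stop the segments when they first leave a small ball around $p$. Their durations tend to infinity, so a subsequence converges to a nonstationary backward half orbit in the ball. Far in the past it contradicts Lemma~\ref{lem:osc}. In (2), a limit of exit points has a bounded backward orbit in $\overline H$. If this lies on the $u$ axis, it is the origin. Otherwise it lies in $H$, and is $\Gamma$ by Lemma~\ref{lem:osc}.
\end{proof}

\begin{lemma}\label{lem:axis}
The backward orbit of any point of $H$ above $p$ reaches $\Pi$. There is an arc $A$ from a point $a\in\Pi$ to $p$, lying above $p$, on which $\dot x>0$ and $\dot u<0$. It depends continuously on the parameter. If $p$ is not a hyperbolic sink, $A$ is the only arc tending to $p$ within $\{x<\kappa\}$.
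\end{lemma}

\begin{proof}
Points above $p$ have $x\leq\kappa$, $u>u_p$ and $\dot u<0$, so the first claim follows from Lemmas~\ref{lem:cone} and \ref{lem:osc}. By Lemma~\ref{lem:cone} and the Perron--Frobenius theorem for cones, $DG(p)$ has a simple real eigenvalue, smaller than the real parts of the other two, with an eigenvector in $\interior C$. It is negative since the trace is. Let $A$ be the upper branch of the corresponding strong stable manifold. Near $p$ we have $-G\in\interior C$ on $A$, and hence this holds along all of $A$.

The characteristic polynomial of \eqref{eq:Lorenz} at $p$ is $s^3+(\lambda+\beta)s^2+\beta(\sigma+\rho)s+2\beta r$, which has no root $s\geq0$. So if $p$ is not a hyperbolic sink, the other two eigenvalues are not real. An orbit tending to $p$ off the strong stable manifold then spirals, and crosses $x=\kappa$.
\end{proof}

\begin{lemma}\label{lem:unimodal}
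If $\Gamma$ exits or is homoclinic, then $x$ has exactly one critical point on $\Gamma$, a maximum greater than $\kappa$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:order}(3), $\Gamma$ projects injectively to the $(x,\dot x)$ plane. If $\dot x=\ddot x=0$ at a point of $\Gamma$, then $G$ is vertical there. By Lemma~\ref{lem:cone}, $\dot x\dot u<0$ at all earlier times, which is false near the origin. So the critical points are nondegenerate. After a first minimum of $x$, the projection would be forced to spiral inside its first turn, and $x$ would stay above that minimum. So there is no minimum. Finally, if $x\leq\kappa$ on all of $\Gamma$, then $\dot w>0$ by \eqref{eq:filter}, whereas $\Gamma$ ends with $w\leq0$.
\end{proof}

\section{Turning around the wing centre}\label{sec:turns}

In this section the parameter is switching. If the arc of $q\in\Pi$ exits, let $T(q)\in\Pi$ be the image of its exit point under the half turn. The map $T$ is an embedding of an open subset of $\Pi$. Let $e\in\Pi$ be the image of the exit point of $\Gamma$ under the half turn, so that the turning number is read off the arc of $e$. Let $I$ be the closed vertical segment from $\{u=0\}$ up to $e$. By Lemma~\ref{lem:order}(3),
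\begin{equation}\label{eq:avoid}
\text{the image of $T$ is disjoint from $I$.}
\end{equation}

Write $A$ as a graph $(w_A(x),u_A(x))$ over $0\leq x<\kappa$, and consider the \emph{wall} under it,
\[
W=\{0\leq x<\kappa,\quad w=w_A(x),\quad 0<u<u_A(x)\}.
\]
Its closure is disjoint from the $u$ axis and from $\Sigma\cup V$, and $\dot x>0$ on $W$. The function $d=w-w_A(x)$ satisfies
\begin{equation}\label{eq:d}
\dot d=x\,(u_A(x)-u)\qquad\text{where }d=0 .
\end{equation}
Thus an orbit meets $W$ in $H$ exactly when $d$ passes from negative to positive values, and it does so transversally.

\begin{definition}
For $q\in H\cup\Pi$, let $m(q)$ be the number of times $t\geq0$ at which the orbit of $q$ meets $W$ before exiting. If the orbit stays in $H$ forever and does not tend to the origin, we set $m(q)=\infty$.
\end{definition}

On $\Pi$, the function $m$ jumps across the segment under $a$. To correct this, let $\varphi$ be the angle around $a$ in the $(w,u)$ plane, measured in full turns from the downward direction, and increasing with $w$ under $a$. On the universal cover of the plane punctured at $a$, define over $\Pi$
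\[
D=m+\lceil\varphi\rceil .
\]

\begin{lemma}\label{lem:count}
\leavevmode
\begin{enumerate}
\item Between a meeting with the plane $x=\kappa$ and a later upward crossing of this plane, an orbit in $H$ meets $W$. So a bound on $m$ bounds the number of sign changes of $x-\kappa$.
\item $m$ tends to infinity at $p$ and at $a$, locally uniformly in the parameter.
\item The functions $D$ and $m|_{\Sigma\cup V}$ are lower semicontinuous. At points whose orbits exit they are locally constant, also with respect to the parameter.
\item Let $q(s)$ be a path in $H\setminus\overline W$ whose points lie on arcs starting in $\Pi$. Along any lift of the path of initial points, $D=m(q(s))+\mathrm{const}$.
\end{enumerate}
\end{lemma}

\begin{proof}
When the orbit enters $x<\kappa$ it has $\dot x<0$, so $d<0$. The next upward crossing is transverse by Lemma~\ref{lem:order}(2), so $d>0$ just before it. This gives (1), and then (2) follows from Lemma~\ref{lem:limits}(1).

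By Lemma~\ref{lem:order}, the orbits in (3) and (4) avoid $A$ and the vertical segment under $p$. They can exit only where $w<0$, away from $\overline W$. So the number of meetings of a compact piece of such an orbit with $W$ changes only when its initial point crosses $W\cap\Pi$. By \eqref{eq:d}, one meeting is lost when $w$ becomes larger than $w_A(0)$, and $\lceil\varphi\rceil$ compensates for it. This proves (4), and (3) at the points where $m<\infty$.

If $m=\infty$, the orbit does not accumulate at the origin, since it would then follow a separatrix and exit. Either $x-\kappa$ changes sign infinitely often, or the orbit tends to $p$, by Lemma~\ref{lem:osc} applied to its limit set. By (1) and (2), $m$ is arbitrarily large nearby.
\end{proof}

Call a plane \emph{spacelike} if $Q$ is negative definite on it. By Lemma~\ref{lem:cone}, a plane containing $G$ and disjoint from $\interior C$ is carried by the flow to planes that are spacelike at all later times. Call a tangent vector $\delta$ \emph{inward} if it spans a spacelike plane with $G$, and
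\[
J(\delta):=\dot x\,\delta w-\dot w\,\delta x=\dot x\,\delta\dot x-\ddot x\,\delta x<0 .
\]
This depends only on $\delta$ modulo $G$. A spacelike plane contains no vertical vector, so $J$ cannot vanish along the orbit. Hence inward vectors remain inward under the forward flow in $H$.

We need two examples. At the point $p+(0,\xi,\eta)$ we have $G=(\xi,-\eta,-\varepsilon\eta)$.
\begin{itemize}
\item On $\Sigma$, where $\xi>0$, the vector $\delta=(0,-1,-\varepsilon)$ is inward. Indeed $Q(\delta)=-1$ and $J(\delta)=-\xi$, and the Gram determinant of $G$ and $\delta$ is
\[
(\xi^2-2\varepsilon\xi\eta+\eta^2)-(\eta-\varepsilon\xi)^2=(1-\varepsilon^2)\,\xi^2>0 .
\]
\item On $V$, the vector $(0,0,-1)$ becomes inward after any positive time. It spans with $G$ the plane $f=0$, which misses $\interior C$, and $J=-\kappa^2\eta t^2/2+O(t^3)$.
\end{itemize}

\begin{lemma}\label{lem:side}
Let $\delta$ be an inward vector on an orbit which stays in $H$ and tends to the origin. Then $\delta$ is transverse to $W^s(0)$, and points to the side whose orbits leave the origin along $\Gamma$.
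\end{lemma}

\begin{proof}
By the Riccati equation associated with \eqref{eq:second}, $\dot x/x$ tends to $\mu$ or to $-\mu'$. Since $x\to0$, we get $(\dot x,\ddot x)/x\to(-\mu',\mu'^2)$. If $\delta$ is transverse to $W^s(0)$, its direction tends to the unstable one, so $\delta\dot x/\delta x\to\mu$ and
\[
J(\delta)\sim-\mu'(\mu+\mu')\,x\,\delta x .
\]
Thus $\delta x>0$ for large $t$, as claimed. Being inward is an open condition, so an inward vector tangent to $W^s(0)$ would give inward vectors on both sides, which we have just excluded.
\end{proof}

In particular, only countably many points of $V$ tend to the origin within $H$. We call them \emph{exceptional}.

\begin{lemma}\label{lem:monotone}
The function $m$ is nondecreasing as one moves down $V$. It is also nondecreasing along any segment of $\Sigma$ with inward direction, including a final point on $V$ if this point is not exceptional.
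\end{lemma}

\begin{proof}
Suppose $m\geq M$ at the start but not throughout. By semicontinuity there is a first point $q$ with $m(q)<M$. Its orbit does not exit, as $m$ is not locally constant there, so it tends to the origin. By Lemma~\ref{lem:side}, the orbits of the points just before $q$ follow it to the origin and leave along the other separatrix. They exit without meeting $W$ again, so they also have $m<M$, a contradiction.
\end{proof}

We can now join $e$ to $a$ without losing turns.

\begin{proposition}\label{pro:tail}
Let $N$ be an integer with $3\leq N\leq n$, and suppose $e\neq a$. There is a simple piecewise smooth path $\tau$ in $\Pi$ from $e$ to $a$, with nonzero derivative at $a$, such that $D\geq N$ along the lift of $\tau\setminus\{a\}$ which starts with $\varphi\in[-\frac12,\frac12)$. If $m=\infty$ near $e$, we may also require that $m=\infty$ at all points of $\tau$ with $u\leq u_p$.
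\end{proposition}

\begin{proof}
Suppose first that the arc of $e$ never meets $x=\kappa$. Then $n=\infty$ and the arc tends to $p$, which is a sink by Lemma~\ref{lem:axis}. Take a point of $A$ near $p$, and a point $q$ of the arc so much nearer to $p$ that it is below the first. The segment between them lies in the local basin of $p$, and its points are above $q$. Their backward orbits reach $\Pi$, by Lemmas~\ref{lem:cone}, \ref{lem:order} and \ref{lem:osc}. So $e$ and $a$ lie in one component of the open set of points whose arcs tend to $p$. There $m=\infty$, and any simple polygonal path will do.

Otherwise, let $q_1\in\Sigma\cup V$ be the first meeting of the arc with $x=\kappa$. By Lemma~\ref{lem:count}(1), $m(q_1)\geq N-1$. If $d(e)\leq0$, the arc also meets $W$ before its first upward crossing. If $d(e)>0$, then $\lceil\varphi\rceil=1$. So $D\geq N$ at $e$. We now move $q_1$ inside $H$, and let $\tau$ be the path of initial points of the corresponding arcs.

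\medskip
\noindent\underline{Along $\Sigma$:} If $q_1\in V$, put $q_2=q_1$ and skip this step. Let $\Sigma_1\subset\Sigma$ be the open set of points whose backward orbits stay in $x<\kappa$ until they reach $\Pi$. It contains $q_1$. The ray from $q_1$ in the direction $(0,-1,-\varepsilon)$ meets the vertical line through $p$. Move $q_1$ slightly in the vertical direction, so that this intersection is neither $p$ nor exceptional. By semicontinuity we keep $D\geq N$ and $m\geq1$.

Follow the ray up to its first point $q_*\notin\Sigma_1$. Being a limit of points of $\Sigma_1$, it has a backward orbit in $\{x\leq\kappa,\ u\geq0\}$ for as long as $x>0$. Hence $q_*\in\Sigma\cup V$, and $m(q_*)\geq1$ by Lemma~\ref{lem:monotone}.

By Lemma~\ref{lem:osc}, $q_*$ lies on an arc. We claim that this arc starts in $\Pi$. Since $m(q_*)\geq1$ and $\dot x>0$ on $W$, the arc has a critical point of $x$ with $x<\kappa$. By Lemma~\ref{lem:unimodal} it is not $\Gamma$, and in the $(x,\dot x)$ half plane this critical point lies in the bounded region cut off by $\Gamma$. The arc starts outside this region, so its projection meets that of $\Gamma$. By Lemma~\ref{lem:order}(3), it cannot start on $\{u=0\}$, which proves the claim.

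As $q_*\notin\Sigma_1$, the first meeting of this arc with $x=\kappa$ is a tangency, at a point $q_2\in V$. By Lemmas~\ref{lem:count}(4) and \ref{lem:monotone}, we have had $D\geq N$ so far.

\medskip
\noindent\underline{Along $V$:} Move from $q_2$ down to $p+(0,0,\eta)$, with $\eta$ small. These points lie on arcs starting in $\Pi$ by Lemma~\ref{lem:axis}, and again $D$ does not decrease.

\medskip
\noindent\underline{To $A$:} Finally, follow the straight segment from $p+(0,0,\eta)$ to the point of $A$ with $u=u_p+\eta$. It lies above $p$. Since $u_A$ is decreasing, it meets $\overline W$ only at its end. The constant in Lemma~\ref{lem:count}(4) is the same as in the previous step, so it does not depend on $\eta$. By Lemma~\ref{lem:count}(2), $D\geq N$ here if $\eta$ is small enough.

\medskip
The path $\tau$ is simple. Indeed, in the first two steps distinct arcs are distinguished by their first meetings with $x=\kappa$. An arc is above $p$ during an initial interval of time, on which $u$ decreases and which ends no later than its first meeting with $x=\kappa$. So the arcs of the last step are distinct from each other and from those of the second step. They are distinct from those of the first step if $\eta$ is small, as the latter stay away from $p$ until they meet $x=\kappa$.

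The last assertion holds because the first step preserves $m=\infty$, and the arcs of the other two steps start with $u>u_p$.
\end{proof}

\section{The homoclinic butterfly and its template}\label{sec:butterfly}

\begin{lemma}\label{lem:path}
Every switching parameter is the initial point of a path in $\mathcal P$ which ends at a parameter $\pi_0$ where $\Gamma$ is homoclinic, and all of whose other points are switching.
\end{lemma}

\begin{proof}
For $\sigma=\beta=1$, the function $Z=y^2+(u-\rho)x^2+x^4/4$ satisfies $\dot Z=-2Z-ux^2$. So $Z<0$ on $\Gamma$, and $x$ cannot vanish there. (This is a special case of a known criterion, see \cite{Chen}.) Join the given parameter to such a parameter in the connected set $\mathcal P$. Switching is an open condition, so there is a first parameter $\pi_0$ on the path which is not switching. By Lemma~\ref{lem:unimodal} and continuity, $x$ is eventually monotone on $\Gamma$ at $\pi_0$. Hence $\Gamma$ tends to the origin or to $p$. The second case contradicts Lemma~\ref{lem:limits}(1), applied to the separatrices of the preceding parameters.
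\end{proof}

Since $\dot u\geq-\beta u$ and $\beta<\mu'$, the loop at $\pi_0$ returns along the positive $u$ axis. Let $E$ be the invariant plane field along $\Gamma$ which tends, as $t\to-\infty$, to the span of the unstable and vertical directions.

\begin{lemma}\label{lem:E}
A vector of $E$ which points upwards modulo the flow as $t\to-\infty$ is inward.
\end{lemma}

\begin{proof}
Near the beginning of $\Gamma$, subtract a multiple of $G$ to write a solution of the linearized equation as $\delta=(0,-x\psi,g)$. Then
\[
\dot\psi=g-\Big(\frac{\dot x}{x}+\frac{\dot w}{\dot x}\Big)\psi,\qquad \dot g=-\beta g+\frac{x\dot u}{\dot x}\,\psi .
\]
As $t\to-\infty$, the two variable coefficients converge exponentially to $\mu+\mu'$ and $0$. So there is a solution with $g\sim e^{-\beta t}$ and $g/\psi\to g_0:=\mu+\mu'-\beta$. It spans $E$ with $G$, and $J(\delta)=-x\dot x\psi<0$. We have $Q(\delta)=-x^2\psi^2$, and the Gram determinant of $G$ and $\delta$, divided by $x^2\psi^2$, tends to
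\[
r^2-(r-\mu g_0)^2=\mu^2g_0(\lambda+\beta)>0 .\qedhere
\]
\end{proof}

By Lemmas~\ref{lem:E} and \ref{lem:side}, the following classical result applies at $\pi_0$; see \cite{ABS77,ABS83}, and \cite{Homburg}, \cite[Chapter 13]{SSTC}.

\begin{theorem*}[Afraimovich--Bykov--Shilnikov]
Let a smooth vector field, commuting with a half turn, have a saddle with eigenvalues $-\mu'<-\beta<0<\mu$, where $\beta<\mu$. Assume that its separatrices are two symmetric homoclinic loops returning along the same weak stable half axis. Assume also that the separatrix value is positive: a vector of $E$ which points along this half axis at $-\infty$ is transverse to the stable manifold, and points at $+\infty$ to the side from which the same loop leaves.

Take a small disc $\Delta$ transverse to one loop, identified with its symmetric image. For all nearby symmetric vector fields, the return map to these discs preserves a uniformly contracted foliation, uniformly transverse to $E$. There is a coordinate $v$ on the space of leaves, vanishing at the separatrix and increasing in the direction of the above vector, and a number $v_0$ tending to $0$ with the perturbation, such that:
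\begin{itemize}
\item orbits with $v=v_0$ tend to the saddle, those with $v>v_0$ next follow the same loop, and those with $v<v_0$ next follow the other loop;
\item the induced map $\Phi$ on leaves tends to $0$ at $v_0$, decreases for $v<v_0$, increases for $v>v_0$, and expands lengths by a factor greater than $2$ on each side.
\end{itemize}
\end{theorem*}

\begin{proposition}\label{pro:local}
For any small enough neighbourhood $U$ of the origin in $\overline\Pi$, and any smaller neighbourhood $U'$, the switching parameters close enough to $\pi_0$ satisfy the following.
\begin{enumerate}
\item $I\subset U'$, and $m=\infty$ near $e$.
\item There is a hyperbolic set $\Lambda$ with exactly one periodic orbit for each primitive cyclic word in $R$ and $L$. Any finite set of words containing both letters gives the corresponding modular link. A block of length $j$ in such a word corresponds to an arc with $m=j$.
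\item Every periodic point of $\Lambda\cap\Pi$ is joined to the origin by a path in $U'\setminus I$ on which $m<\infty$.
\item $T(U)\subset\{w\leq u\}$ and $T(U\cap\{w\leq u\})\subset U'$, wherever $T$ is defined. A periodic orbit of $T$ contained in $U$ lies in $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\Delta\subset\Sigma$. By \eqref{eq:second}, $x$ has at most one zero during a passage near the origin. So an orbit exits exactly when it changes loops, and $v_0>0$ for a switching parameter. Thus $\Phi$ has a fixed point $v_1\in(v_0,2v_0)$, giving a periodic orbit $\gamma\subset H$, and $\Phi(0)>2v_0>v_1$.

On the leaf $v=v_1$ we have $m=\infty$. By Lemma~\ref{lem:E}, segments of $\Delta$ parallel to $E$ are inward in the direction of increasing $v$. So $m=\infty$ for $v\geq v_1$, by Lemma~\ref{lem:monotone}. This proves (1), since $e$ tends to the origin as the parameter tends to $\pi_0$, and its arc meets $\Delta$ at $v=\Phi(0)$.

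On each side of $v_0$ there is an interval which $\Phi$ maps onto $[0,v_1]$. The complete orbits which keep returning with $v\in[0,v_1]$ therefore form a hyperbolic set $\Lambda$, coded by all sequences of $R$ and $L$. Collapsing the stable leaves puts $\Lambda$ on a template with one band along each loop. The loops lie on opposite sides of $x=0$, and each is a graph over a simple closed plane curve, by Lemma~\ref{lem:order}(3). The twist of a band is the framing of $\gamma$ given by its unstable manifold. The tangent planes of this manifold are limits of forward images of spacelike planes, so they are spacelike and contain no vertical vector. As $\gamma$ projects to a simple curve, the framing is zero. The bands are thus unknotted, unlinked and untwisted, and we have the Lorenz template, for one of the two orientations of $S^3$. By \cite{Ghys} its links are the modular links with the same words.

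The loop meets $W$ exactly once. Indeed, $d$ passes from negative to positive values on its rising part, and by \eqref{eq:d} it could only pass back at a point above $A$, which Lemma~\ref{lem:order}(3) forbids. This proves (2).

For (3), take the last intersection of the orbit with $\Delta$ before the given point, and slide it along its unstable curve towards the leaf $v=v_0$. The corresponding point of $\Pi$ stays in $U'$, tends to the origin, and avoids $I$ by \eqref{eq:avoid}. Its arc meets $\Delta$ with $v<v_1$. After finitely many returns it has $v\leq v_0$, so $m<\infty$.

For (4), an arc starting in $U$ follows $\Gamma$ to $\Delta$. If it exits, then $v<v_1$, and it stays near the loop until it exits. It makes its last approach to the origin along the $u$ axis, with $(x,w)$ decaying faster than $u$, so it exits with $|w|\leq u$. Suppose also that it starts with $w\leq u$. Since $\beta<\mu'$, its displacement from $\Gamma$ on leaving the origin is nearly in the direction of Lemma~\ref{lem:E}, so it meets $\Delta$ with $v>0$. At its last return we then have $0<v<v_0$, and its exit point tends to the origin with $v_0$. In particular, a periodic orbit of $T$ in $U$ always returns with $v\in[0,v_1]$.
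\end{proof}

\section{The modular links}\label{sec:links}

We now turn to Theorem~\ref{thm:main}. Fix a switching parameter $\pi$ and an integer $N$ with $3\leq N\leq n$. Take the path of Lemma~\ref{lem:path}, and on it a parameter $\pi'$ satisfying Proposition~\ref{pro:local}. We choose $U$ so small that $u<u_p$ and $w<w_A(0)$ on it, and let $U'$ be a quarter disc whose closure is contained in the interior of $U$.

Along the path from $\pi$ to $\pi'$ the turning number may drop, and periodic orbits may be lost. To prevent this, we change the way the two half spaces are glued together. A \emph{gluing} is a diffeomorphism $h$ of $\overline\Pi$ which preserves each boundary ray and is the identity outside a bounded set. It replaces $T$ by $h\circ T$. We call $b=h(e)$ the \emph{tip}, and equip the gluing with a \emph{tail}, a simple path from $b$ to $a$ which is constant if $b=a$.

We construct a continuous family of parameters, gluings and tails, indexed by $s$, in four stages.

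\medskip
\noindent\underline{Stage 1:} The parameter is $\pi$. If $e=a$ there is nothing to do. Otherwise let $\tau\colon[0,1]\to\Pi$ be given by Proposition~\ref{pro:tail}. Choose a smooth path $a'_s$ in $\Pi$ from $a$ to $e$ which avoids $I$ for $0<s<1$, and arrives with nonzero horizontal velocity. If $a\in I$, let it start towards increasing $w$.

Identify $\Pi$ with $\mathbb C$ by $\log w+i\log u$. The complex affine maps sending $(e,a'_s)$ to $(\tau(s),a)$ start at the identity, and converge to an invertible map as $s\to1$. By isotopy extension, there are compactly supported diffeomorphisms $h_s$ of $\Pi$, with $h_0=\mathrm{id}$, which agree with these maps on a large disc. The tail is $\tau|_{[s,1]}$. At the end $h_1(e)=a$, and $a\notin h_s(I)$ for $0<s<1$.

\medskip
\noindent\underline{Stages 2 and 3:} Stage 3 is the same construction at $\pi'$, run backwards, with a path $\tau$ satisfying the last assertion of Proposition~\ref{pro:tail}. In Stage 2 the parameter moves from $\pi$ to $\pi'$, and the gluings are compactly supported diffeomorphisms of $\Pi$ sending $e$ to $a$. They can be chosen to match Stages 1 and 3, because the group of compactly supported diffeomorphisms of the plane fixing a point is connected \cite{Smale}.

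\medskip
\noindent\underline{Stage 4:} The parameter $\pi'$ and the tail are fixed. The gluings start at the identity, move points radially towards the origin, and are the identity on $U'$. The last one maps $B\cap\overline\Pi$ into $U$.

\subsection{Assigning exponents to arcs}

For each $s$, let the \emph{cut} $c$ be the path in the $(w,u)$ plane which comes up vertically from $u=-\infty$ to the foot of $I$, then follows $h_s(I)$, and then follows the tail to $a$. Lift it to a path $\tilde c$ in the universal cover of the punctured plane, with $\varphi\to0$ at its beginning. Since the gluings form a $C^1$ compact family and the tails have a tangent at $a$, the angle $\varphi$ is bounded on $\tilde c$, uniformly in $s$. By continuity, the tail lifts as in Proposition~\ref{pro:tail}. (If $a\in I$, the objects attached to the identity gluing are defined as limits from Stage 1 or 3.)

If the cut is simple, we assign to an arc the value of $D$ between $\tilde c$ and its neighbouring lift. The tail may however cross $h_s(I)$, and then we count with signs. For $\tilde q\notin\tilde c$, let $\vartheta(\tilde q)$ be the algebraic intersection number of $\tilde c$ with the ray from $\tilde q$ on which $\varphi$ increases at constant distance from $a$. We choose the sign so that $\vartheta=1$ for very negative $\varphi$. Writing $\tilde q+1$ for the deck translation, put
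\[
\chi(\tilde q)=\vartheta(\tilde q)-\vartheta(\tilde q+1).
\]
This is locally constant off $\tilde c\cup(\tilde c-1)$, and vanishes for large $|\varphi|$.

Let $\Omega$ be the open set of pairs $(s,q)$ such that $q\in\Pi\setminus h_s(I)$ and the arc of $q$ exits. For $1\leq j\leq N-2$, let $\tilde q_j$ be the unique lift of $q$ with $D=j$. It does not lie on $\tilde c\cup(\tilde c-1)$, because $D\geq N-1$ on both of the lifted tails. So $\chi(\tilde q_j)$ is a locally constant function on $\Omega$.

\begin{definition}
Let $\Omega_j\subset\Omega$ be the set where $\chi(\tilde q_j)=1$, and $\chi(\tilde q_i)=0$ for all other $1\leq i\leq N-2$. We say that its points have \emph{exponent} $j$.
\end{definition}

The sets $\Omega_j$ are pairwise disjoint, and each is open and closed in $\Omega$.

\begin{lemma}\label{lem:exponent}
\leavevmode
\begin{enumerate}
\item $m$ is bounded on $\Omega_j$.
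\item The closure of $\Omega_j$ contains no pair $(s,b)$ with $b$ the tip.
\item Near the $u$ axis, a point of $\Omega$ has exponent $j$ if and only if $m=j$. In Stage 4 the same holds for the periodic points of $\Lambda\cap\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Omega_j$ we have $m=j-\lceil\varphi(\tilde q_j)\rceil$, and $\varphi$ is bounded where $\chi\neq0$. This gives (1). Together with Lemma~\ref{lem:count}(2), it gives (2) when $b=a$.

If $b\neq a$, it is enough to consider Stage 1, as Stage 3 is identical and the cut does not move in Stage 4. Let $\tilde b$ be the tip on $\tilde c$. We claim that $\vartheta(\tilde b-k)=1$ for all $k\geq1$. The cut passes through $b$ only once, so these numbers do not depend on $s<1$. For $s$ close to $1$, the preimage of the tail under $h_s$ is a short, nearly horizontal path from $e$. It meets $I$ only at $e$, so the cut is simple. Its lifts are then disjoint and ordered, and the claim follows. Thus $\chi=0$ near $\tilde b-k$ for $k\geq2$, while $D\geq N-1$ near the remaining lifts of $b$. This proves (2).

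The cut is disjoint from the half plane $w\leq0$. So near the $u$ axis, $\chi=1$ on the sheet $-1<\varphi<0$, where $D=m$, and $\chi=0$ on the other sheets. In Stage 4, we have $m=\infty$ on the part of the tail lying in $U$. So the paths of Proposition~\ref{pro:local}(3) avoid the cut, and $\chi$ has the same values along them as at the origin.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $1\leq j_1,\dots,j_{2k}\leq N-2$. The set of all $(s,q_1,\dots,q_{2k})$ with
\[
(s,q_i)\in\Omega_{j_i},\qquad q_{i+1}=h_s(T(q_i))\qquad(i\in\mathbb Z/2k)
\]
is compact.
\end{lemma}

\begin{proof}
Outside a large ball the gluings are the identity, and $x^2+y^2+(z-\sigma-\rho)^2$ strictly decreases along the flow. So all these cycles of arcs lie in a fixed bounded set. Take a sequence of them for which $s$ and the $q_i$ converge. By Lemmas~\ref{lem:exponent}(1) and \ref{lem:count}(1), the number of sign changes of $x-\kappa$ on the arcs is bounded.

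Suppose the duration of the arc of $q_i$ is unbounded. By Lemma~\ref{lem:limits}(2), along a subsequence $T(q_i)$ tends to $e$ or to the origin. In the second case $q_{i+1}$ tends to the origin, so its arc follows $\Gamma$ and $T(q_{i+1})\to e$. In both cases one of the points tends to the tip, contradicting Lemma~\ref{lem:exponent}(2). So the durations are bounded.

If all the limit points were on the $u$ axis, the arcs would tend to this axis and would eventually have $m=0$, contradicting Lemma~\ref{lem:exponent}(3). So some limit point has $w>0$. Its arc exits, with $u>0$, and hence the next limit point lies in $\Pi$. Going around the cycle, all limit points lie in $\Pi$ and have exiting arcs. By \eqref{eq:avoid} they avoid $h_s(I)$. Thus they lie in $\Omega$, in which the sets $\Omega_j$ are closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a modular link of height at most $n-2$, and choose $N$ so that its height is $N-2$. Let $M$ be the total number of blocks in its words. Consider the map sending $(q_i)$ to $(h_s(T(q_{i-1})))$, where the indices are cyclic within each word. It is defined on the open subset of $\Pi^M$ where each $q_i$ has the exponent prescribed by its block. By Lemma~\ref{lem:compact}, the set $\mathcal K$ of its fixed points, for all $s$ together, is compact.

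Each point of $\mathcal K$ defines a link. Take the arcs of the $q_i$ with $i$ odd, and the images under the half turn of those with $i$ even. Pull the two half spaces apart and insert a slab between them. Across the slab, join $q=T(q_i)$ to $h_s(q)$ along the isotopy $t\mapsto t\,h_s(q/t)$, $0<t\leq1$, which starts at the identity. Use the symmetric isotopy for crossings in the opposite direction. The words are primitive and distinct, and the sets $\Omega_j$ are disjoint, so points $q_i$ of the same parity are distinct. The resulting curves are therefore embedded and disjoint. They vary continuously, so their link type is locally constant on $\mathcal K$. When $h_s$ is the identity, they are periodic orbits of \eqref{eq:Lorenz}.

Consider the end of Stage 4. The gluing is radial towards the origin, so it maps $B$ and every larger concentric ball into itself. Hence all periodic orbits of $h_s\circ T$ lie in $B$, and therefore in $U$. The gluing preserves $\{w\leq u\}$, so by Proposition~\ref{pro:local}(4) they lie in $U'$ and belong to $\Lambda$. By Lemma~\ref{lem:exponent}(3) and Proposition~\ref{pro:local}(2), there is exactly one fixed point with the prescribed exponents. It is hyperbolic, and so has index $\pm1$. It is present throughout Stage 4, so its link type is that of the corresponding orbits of $\Lambda$, which is the given modular link.

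Let $\mathcal K_0$ be the open and closed subset of $\mathcal K$ with this link type, the components being labelled by their words. By the homotopy invariance of the fixed point index \cite[VII.5]{Dold}, the index of the slice of $\mathcal K_0$ at $s$ does not depend on $s$. It equals $\pm1$ at the end of Stage 4, so the slice at the beginning of Stage 1 is not empty. There the parameter is $\pi$ and the gluing is the identity, and we obtain the required periodic orbits of the Lorenz equations.
\end{proof}

Corollary~\ref{cor:all} is the case $n=\infty$.

\end{document}
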